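# The six rank-two singularities of Einstein four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let smooth Einstein 4-manifolds degenerate to an orbifold point $p$ with anti-self-dual bubbles. It is known that the self-dual curvature operator $R$ has $\det R(p)=0$. Biquard proposed that in the generic case, rank $R(p)=2$, every Kleinian singularity can be desingularized once finitely many further obstructions vanish. We show that this is false. Rank two occurs for exactly six singularities: $A_1$, $A_2$, $A_3$, $D_4$, $\frac14(1,1)$ and $\frac18(1,3)$. At every other singularity, $R(p)$ must have the form it has for a Kähler–Einstein metric. The obstruction is local and holds for arbitrary bubble trees. We also find a new wall in the Dirichlet problem for Poincaré–Einstein metrics, made of orbifolds with an $A_2$ point.

## 1. Introduction

For an oriented 4-manifold with $\mathrm{Ric}=\Lambda g$, put
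$$R=W_++\tfrac{1}{12}\mathrm{Scal}\in\mathrm{End}(\Lambda^+),\qquad \operatorname{tr}R=\Lambda .$$
For a Kähler–Einstein metric the eigenvalues of $R$ are $(\Lambda,0,0)$. We write $SU(2)\subset SO(4)$ for the subgroup acting trivially on $\Lambda^+$.

Let $p$ be an isolated singular point, with group $\Gamma\neq1$, of an oriented Einstein orbifold $(X,g)$. A *desingularization at $p$* is a sequence of smooth oriented Einstein manifolds $(M_i,g_i)$, not necessarily complete, with compact balls $\bar B(p_i,r_0)$ converging to $\bar B(p,r_0)$. The convergence is Gromov–Hausdorff, and is smooth and orientation-preserving away from $p$.

Following [LO], the desingularization is *admissible* if all its bubbles have $W_+=0$. Every known Ricci-flat ALE space has this property for one orientation. Admissibility is automatic if $\Gamma\subset SU(2)$ and $M_i$ has the topology of the minimal resolution near $p_i$ (Lemma 2.1).

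### Previous results

* Biquard [B1] found the obstruction $\det R(p)=0$ at an $A_1$ point. For a nondegenerate Poincaré–Einstein orbifold it is also sufficient. Where $R(p)$ has rank two it defines a wall in the space of conformal infinities, which any extension of Anderson's degree theory [A2] must take into account.
* In [B2] he showed that the smooth metrics lie on the side $\det R(p)>0$. Still assuming rank two, he partially desingularized every Kleinian singularity and proposed to iterate.
* In [B3] he carried out the iteration for $A_2$, imposing one more equation on the 4-jet of $g$. Both papers state the expectation that $A_k$ can be desingularized when $k$ obstructions vanish, and [B3] extends it to $D_k$ and $E_k$.
* Ozuch [O1, O2] proved the determinant obstruction for general limits of closed Einstein manifolds with Kähler bubble trees.
* Ozuch [O3] obtained rank $R(p)\le1$ for compact orbifolds with $A_1$ points under global hypotheses: integrability, together with rigidity, stability or a transversality condition. He notes that his proof extends to other Kleinian points.
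* LeBrun and Ozuch [LO] proved that singular compact Hermitian admissible limits with $\Lambda>0$ are Kähler.

### New results

**Theorem A.** *Suppose that $(X,g)$ has an admissible desingularization at $p$. Then $\det R(p)=0$. Moreover $R(p)$ has eigenvalues $(\Lambda,0,0)$ unless the singularity is one of*
$$A_1,\quad A_2,\quad A_3,\quad D_4,\quad \tfrac14(1,1),\quad \tfrac18(1,3).$$
*Each of these six occurs, with $R(p)$ of rank two, in an admissible limit of complete smooth Poincaré–Einstein manifolds.*

So at a rank-two point of type $A_k$ ($k\ge4$), $D_k$ ($k\geq5$) or $E_k$, no condition on higher jets allows a desingularization on the minimal resolution. Outside the six cases, the conclusion of [O3] holds with no global hypothesis, and a Ricci-flat limit has $W_+(p)=0$.

When $R(p)$ has rank two, let $\mu,\nu$ be its nonzero eigenvalues. Let $\lambda$ be the eigenvalue function vanishing at $p$, and $\pm J$ the almost complex structure given by its eigenline. For a function $u$, define $\kappa(u)\ge0$ by requiring that the trace-free $J$-invariant part of $\nabla^2u$ have eigenvalues $\pm\kappa(u)$. Set
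$$\kappa_p=\kappa\big(-\lambda/\mu\nu\big)(p).$$
This is an invariant of the 4-jet of $g$.

**Theorem B.** *In Theorem A, let $\Gamma\subset SU(2)$ and let $R(p)$ have rank two. Then $\kappa_p$ and the bubble tree are as follows, where EH is the Eguchi–Hanson space.*

| Type | Constraint | First bubble | Deeper bubbles |
|---|---|---|---|
| $A_1$ | none | EH | none |
| $A_2$ | $\kappa_p<1/3$ | Gibbons–Hawking, three collinear centres, spacing ratio $(1+3\kappa_p):(1-3\kappa_p)$ | none |
| $A_2$ | $\kappa_p=1/3$ | Gibbons–Hawking, centres of multiplicities 1 and 2 | one EH |
| $A_3$ | $\kappa_p=0$ | $\mathrm{EH}/\mathbb Z_2$ | two EH |
| $D_4$ | $\kappa_p=0$ automatically | $\mathrm{EH}/(\mathbb Z_2\times\mathbb Z_2)$ | three EH |

*In particular, an $A_2$ point with $\kappa_p>1/3$ has no admissible desingularization.*

The two-step construction of [B3] corresponds to the boundary case $\kappa_p=1/3$. The next theorem shows that the second $A_2$ obstruction is an inequality, so $A_2$ points also produce a wall of codimension one.

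A Poincaré–Einstein metric is a conformally compact metric with $\mathrm{Ric}=-3g$ and smooth conformal infinity. It is *nondegenerate* if $P=\frac12\nabla^*\nabla-\mathring{\mathrm{Rm}}$ has no $L^2$ kernel. Nearby conformal infinities then have nearby fillings, which depend smoothly on them [B0, L].

**Theorem C.** *Let $(X,g_0)$ be a connected nondegenerate Poincaré–Einstein orbifold. Suppose that each singular point $p$ has rank $R(p)=2$ and is either of type $A_1$, or of type $A_2$ with $\kappa_p<1/3$. Let $g_\sigma$ be the orbifold fillings of a smooth path of conformal infinities $\gamma_\sigma$, with*
$$\tfrac{d}{d\sigma}\big|_{\sigma=0}\det R(g_\sigma)(p)>0\quad\text{at every singular point.}$$
*Such paths exist. For every small $\sigma>0$, the minimal resolution of $X$ carries a smooth Poincaré–Einstein metric with conformal infinity $\gamma_\sigma$. These metrics converge to $g_0$ as $\sigma\to0$.*

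We do not determine which germs of rank at most one can be desingularized, and we do not claim uniqueness in Theorem C.

**Method.** On each bubble the rescaled eigenvalue $\lambda$ converges to a function $u$ with $\Delta u=4$. This function has mean zero on every exceptional curve and vanishes at every singular point, and $\kappa(u)$ is transmitted across the necks. A convexity argument then leaves only the listed trees. The use of the connection on $\Lambda^+$ and of the potential $m$ below comes from [B2]. The gluing in Section 6 follows the scheme of [B1].

## 2. Preliminaries

We write $\Delta=\operatorname{tr}\nabla^2$ and $e$ for the Euclidean metric, and we pass to subsequences freely.

Let $\omega_1,\omega_2,\omega_3$ be an orthogonal frame of $\Lambda^+$ with $|\omega_j|^2=2$ and $J_1J_2=J_3$. For an Einstein metric,
$$\nabla\omega_1=a_3\otimes\omega_2-a_2\otimes\omega_3,\qquad da_1+a_2\wedge a_3=-R\omega_1, \tag{1}$$
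and cyclically. The Weitzenböck formula for $W_+$ [D] uses only that $W_+$ is divergence-free and that Scal is constant. It reads
$$\Delta R=2\Lambda R-2R^2-4\operatorname{adj}R, \tag{2}$$
where adj is the adjugate matrix.

Put $Z=\nabla R$. Commuting $\nabla$ with $\Delta$ involves only Ric and the curvature of $\Lambda^+$. Hence
$$\Delta Z=R*Z \tag{3}$$
for a universal bilinear map $*$. Note that $W_-$ appears in neither (2) nor (3).

### Bubble trees

We use the standard structure theory of noncollapsed Einstein 4-manifolds [A1, BKN, Ba], with the neck coordinates of [O1, §6]. Its proofs are local, and the required $L^2$ curvature bound follows from [CN, Theorem 1.13]. It gives a finite tree with root $(X,p)$ and the following properties.

1. Every other vertex is a *bubble*: a nonflat Ricci-flat orbifold $Y$ with finitely many singular points, ALE of order 4, with group $\Gamma_Y\ne1$ at infinity. It is a pointed limit of $\varepsilon_i^{-2}g_i$, and the convergence is smooth on the regular part $Y^{\rm reg}$. We write $\rho\ge1$ for a radius function on $Y$.
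2. Exactly one child $Y$ is attached at $p$ and at each singular point $q$ of a bubble, and $\Gamma_Y$ is the local group there.
3. Let $\varepsilon_i\ll\varepsilon_i'$ be the scales of a child and its parent, with $\varepsilon_i'=1$ for the root. The two are joined by a neck $\{L_0\varepsilon_i\le r\le\varepsilon_i'/L_0\}\subset\mathbb R^4/\Gamma_Y$ on which
$$|\partial^l(g_i-e)|\le C_l\,r^{-l}\eta_i,\qquad \eta_i=(\varepsilon_i/r)^\delta+(r/\varepsilon_i')^\delta . \tag{4}$$
Here $L_0$ and $\delta\in(0,1)$ are fixed.

The necks carry no energy in the limit, so admissibility is equivalent to
$$\lim_{r\to0}\ \limsup_{i\to\infty}\int_{B(p_i,r)}|W_+|^2=0. \tag{5}$$
Let $U_i\subset M_i$ be the region enclosed by the image of a small sphere around $p$.

**Lemma 2.1.** *If $\Gamma\subset SU(2)$ and $U_i$ has the Euler characteristic and signature of the minimal resolution, then (5) holds.*

*Proof.* The Gauss–Bonnet and signature formulas express $(2\chi+3\tau)(U_i)$ as $\frac1{4\pi^2}\int(2|W_+|^2+\mathrm{Scal}^2/24)$ plus scale-invariant boundary terms. Let $i\to\infty$ and then shrink the sphere. The boundary terms tend to those of the unit sphere in $\mathbb R^4/\Gamma$. The same formula for a Kronheimer metric [K] shows that these alone equal $2\chi+3\tau$. ∎

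**Lemma 2.2.** *The map $\Gamma_Y\to\pi_1(Y^{\rm reg})$ is onto. In an admissible tree with $\Gamma\subset SU(2)$, every bubble is hyperkähler.*

*Proof.* Volume comparison on the universal orbifold cover shows that $\pi_1(Y^{\rm reg})$ is finite. This cover has one end, since otherwise it would split off a line and be flat. This gives surjectivity.

If $W_+=0$ then $\Lambda^+$ is flat. If also $\Gamma_Y\subset SU(2)$, its holonomy is trivial on the end, hence everywhere. So $Y$ is hyperkähler and its local groups lie in $SU(2)$. Now induct down the tree. ∎

Until Section 5.2, the desingularization is admissible and $\Gamma\subset SU(2)$.

## 3. Estimates through the bubble tree

**Lemma 3.1.** *For some $r_1>0$, the tensors $R$ and $Z$ are uniformly bounded on $B(p_i,r_1)$. For every domain $\Omega$ in this ball, $\sup_\Omega|Z|\le2\sup_{\partial\Omega}|Z|$.*

*Proof.* The Ricci and volume bounds give a uniform Sobolev inequality. By (2), $\Delta|W_+|\ge-C(1+|W_+|)|W_+|$. By (5), the $L^2$ norm of $W_+$ is small on a fixed small ball. Moser iteration then bounds $W_+$ on a smaller ball.

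Integrating (2) against $R$ with a cutoff bounds $Z$ in $L^2$. By (3), $\Delta|Z|\ge-C|Z|$, so Moser iteration bounds $Z$. The same inequality and the Sobolev inequality give
$$\sup_\Omega|Z|\le\sup_{\partial\Omega}|Z|+C\operatorname{vol}(\Omega)^{1/2}\sup_\Omega|Z|.$$
For small $r_1$ the last term can be absorbed. ∎

Consequently, on each bubble $R(g_i)$ converges to a parallel endomorphism $R_Y$ with the same eigenvalues as $R(p)$.

Lift a neck to $\mathbb R^4$, with coordinate $y$, and regard $Z$ as a vector-valued function. Let $K_i=\sup|Z|/r$ over the neck.

**Lemma 3.2.** *There are linear maps $A_i$ such that, for $8L_0\varepsilon_i\le r\le\varepsilon_i'/(8L_0)$,*
$$|Z-A_iy|+r|\partial Z-A_i|\le CK_i\,r\,\eta_i. \tag{6}$$

*Proof.* By (3), (4) and Schauder estimates, $|\Delta_eZ|\le CK_i\eta_i/r$ for $2L_0\varepsilon_i\le r\le\varepsilon_i'/(2L_0)$.

For $\beta\notin\mathbb Z$ and $|f|\le r^{\beta-2}$, the equation $\Delta_ew=f$ has a solution on $\mathbb R^4\setminus0$ with $|w|+r|\partial w|\le Cr^\beta$. Split $\Delta_eZ$ according to the two terms of $\eta_i$, extend by zero, and use $\beta=1\pm\delta$. We obtain $w$ with $|w|+r|\partial w|\le CK_ir\eta_i$ such that $Z-w$ is harmonic on the annulus and bounded by $CK_ir$.

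Expand $Z-w$ in homogeneous harmonic functions, and let $A_iy$ be the term of degree one. Estimating at the outer end bounds the terms of degree at least 2 by $CK_ir^2/\varepsilon_i'$. Estimating at the inner end bounds the terms of degree at most 0 by $CK_i\varepsilon_i$. Both bounds are at most $CK_ir\eta_i$, and the gradient bounds follow in the same way. ∎

**Proposition 3.3.** *On every neck $K_i$ is bounded. On bounded regions of a bubble of scale $\varepsilon_i$, including the deeper bubbles they contain, $|Z|_{g_i}\le C\varepsilon_i$.*

*Proof.* For each bubble, the second assertion follows from the first by the maximum principle of Lemma 3.1. We prove the first by induction from the root. So we may assume $|Z|\le C\varepsilon_i'$ on compact subsets of the regular part of the parent.

Suppose $K_i\to\infty$. At $r=\theta\varepsilon_i'$, estimate (6) gives $|A_i|\le C_\theta+CK_i(\theta^\delta+o(1))$. Since $\theta$ is arbitrarily small, $A_i/K_i\to0$.

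By (6) again, $\eta_i$ is bounded below at a point where $|Z|/r=K_i$. At that point either $r\ge\varepsilon_i'/C$ or $r\le C\varepsilon_i$. The induction hypothesis excludes the first case.

By Lemma 3.1 and (3), the components of $Z/(K_i\varepsilon_i)$ in orthonormal frames therefore converge on $Y^{\rm reg}$ to a nonzero solution of $\Delta Z_\infty=0$. It is bounded near the singular points, so it extends smoothly across them. By (6), it is $O(\rho^{1-\delta})$.

In the parallel frame of $\Lambda^+$, the components of $Z_\infty$ are harmonic 1-forms of sublinear growth. At infinity such a form is a constant covector plus a decaying term. The covector is $\Gamma_Y$-invariant, hence zero. So $|Z_\infty|$ is subharmonic and decays. Thus $Z_\infty=0$, a contradiction. ∎

## 4. The limiting equations on a bubble

Fix a bubble $Y$, with parallel frame $\omega_j$ and scale $\varepsilon=\varepsilon_i$.

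**Lemma 4.1.** *The forms $R_Y\omega_j$ are exact.*

*Proof.* The group $\pi_1(Y^{\rm reg})$ is finite, and the links of the singular points are rational homology spheres. So $H_2(Y;\mathbb R)$ is spanned by maps $S^2\to Y^{\rm reg}$.

Pull back by such a map frames $\hat\omega_j\to\omega_j$ for $\varepsilon^{-2}g_i$. The connection forms $a$ tend smoothly to zero. The curvature forms are $-\varepsilon^2R(g_i)\hat\omega_j$. After a change of frame tending to the identity, $d^*a=0$ on $S^2$. Then
$$\|a\|_{W^{1,2}}\le C\|da\|_{L^2}\le C\varepsilon^2+o(1)\|a\|_{L^2},$$
so $\|a\|_{L^2}=O(\varepsilon^2)$. Integrating (1) gives $\varepsilon^2\int_{S^2}R(g_i)\hat\omega_j=O(\varepsilon^4)$. ∎

The next lemma is the part of Kronheimer's classification [K] that we need. We include a proof because $Y$ may be singular.

**Lemma 4.2.** *Let $Y$ be a nonflat hyperkähler ALE orbifold with $\omega_2,\omega_3$ exact. Then $\omega_1$ is not exact. There are a function $m\sim\rho^2/2$ with $\Delta m=4$ and a crepant partial resolution $\pi:(Y,J_1)\to\mathbb C^2/\Gamma_Y$ which maps $\nabla m$ to the Euler field. The metric is determined by $\pi$ and $[\omega_1]$.*

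*Proof.* Solve $\Delta m=4$ with $m=\rho^2/2+O(\rho^{-1})$. If $\omega_j$ is exact, then $\omega_j-\frac12dd^c_jm$ is exact, anti-self-dual and $O(\rho^{-3})$. By Stokes' theorem it vanishes. So $\nabla^2m-g_Y$ is $J_j$-anti-invariant.

This holds for $j=2,3$, so $\nabla^2m$ is $J_1$-invariant. If $\omega_1$ were also exact, we would have $\nabla^2m=g_Y$ and $Y$ would be a flat cone.

Thus the flow $\varphi_t$ of $\nabla m$ is $J_1$-holomorphic, and it multiplies $\omega_2+i\omega_3$ by $e^{2t}$. On the set of points that escape to infinity, define $\pi=\lim_{t\to\infty}e^{-t}\varphi_t$ using the ALE coordinates. This is a biholomorphism onto $(\mathbb C^2\setminus0)/\Gamma_Y$. It equals $\mathrm{id}+O(\rho^{-2})$, satisfies $\pi\varphi_t=e^t\pi$, and preserves the holomorphic 2-form. It extends continuously by zero to the remaining compact set, and the extension is holomorphic by Radó's theorem. So $\pi$ is a crepant partial resolution.

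Two such Kähler forms in the same class differ by $dd^cf$ with $f$ decaying, by the same Stokes argument. Their volume forms agree, so $f=0$ by the maximum principle. ∎

Lemmas 4.1 and 4.2 give $\det R(p)=0$.

**From now on assume rank $R(p)=2$.** On each bubble choose $\omega_1$ spanning $\ker R_Y$. Then $\omega_2,\omega_3$ are exact, Lemma 4.2 applies, and $\pi$ has at least one exceptional curve. Near $p_i$, let $\lambda_i$ be the simple eigenvalue of $R(g_i)$ close to zero.

**Proposition 4.3.** *On each bubble, $-\lambda_i/(\mu\nu\varepsilon_i^2)$ converges on $Y^{\rm reg}$ to a smooth orbifold function $u_Y$ with the following properties.*

* **(a)** $\Delta u_Y=4$ *and* $u_Y=O(\rho^2)$.
* **(b)** $\int_\Sigma u_Y\,\omega_1=0$ *for every irreducible exceptional curve* $\Sigma$.
* **(c)** $u_Y(q)=0$ *at every singular point* $q$.
* **(d)** *If $Y$ is attached at $q\in Y'$, then $\kappa(u_Y)$ tends to $\kappa(u_{Y'})(q)$ at infinity. If $Y$ is the first bubble, it tends to $\kappa_p$.*

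*Proof.* On compact subsets of $Y^{\rm reg}$, choose frames $\hat\omega_j\to\omega_j$ with $R\hat\omega_1=\lambda_i\hat\omega_1$. Differentiating this equation gives
$$Z\hat\omega_1=d\lambda_i\otimes\hat\omega_1+(\lambda_i-R)\nabla\hat\omega_1 .$$
By Proposition 3.3, the forms $\varepsilon^{-2}d\lambda_i$, $\varepsilon^{-2}a_2$ and $\varepsilon^{-2}a_3$ converge. Their limits are constant linear combinations of the components of $\lim Z/\varepsilon$. This limit is harmonic, locally bounded and $O(\rho)$, so all three limits are smooth on the orbifold. Call the last two $b_2$ and $b_3$.

Since $a_1\to0$, equation (1) gives $db_j=-R_Y\omega_j$ for $j=2,3$. It also shows that
$$\varepsilon^{-2}\lambda_i\hat\omega_1+\varepsilon^{-4}a_2\wedge a_3=-\varepsilon^{-4}da_1 \tag{7}$$
is exact. Integrate (7) over a cycle in $Y^{\rm reg}$ on which $\omega_1$ has nonzero period. Since $\varepsilon^{-2}\lambda_i$ has bounded gradient, it follows that it is locally bounded. So $u_Y$ exists and is $O(\rho^2)$.

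(a) By (2), $\Delta_{g_i}\lambda_i=-4\mu\nu+o(1)+O(|Z|^2)$ on the bubble, and $Z\to0$ there.

(b) By (7), the form $-\mu\nu\,u_Y\omega_1+b_2\wedge b_3$ has zero periods. The forms $\omega_2,\omega_3$ vanish on the holomorphic sphere $\Sigma$. So $b_2,b_3$ restrict to closed, hence exact, forms on $\Sigma$, and $\int_\Sigma b_2\wedge b_3=0$.

(c) Consider the neck attached at $q$. We have just shown, for the child, that $|\lambda_i|\le Cr^2$ at its inner end. Also $|d\lambda_i|\le Cr$ throughout the neck. So $|\lambda_i|\le Cr^2$ on the whole neck, and $u_Y(q)=0$.

(d) Let $v$ be a unit eigenvector for $\lambda_i$ on the lifted neck. By (4), (6) and Proposition 3.3, in coordinates,
$$\nabla^2R=A_i+O(\eta_i),\qquad |\partial v|\le C\eta_i/r,\qquad \nabla^2\lambda_i=\langle(\nabla^2R)v,v\rangle+O(r^2),$$
with $A_i$ bounded. Hence $\kappa(-\lambda_i/\mu\nu)$ has oscillation $O(L^{-\delta})$ on $L\varepsilon_i\le r\le\varepsilon_i'/L$. At the two ends it converges to the functions $\kappa$ of the child and of the parent. Let $i\to\infty$, then $L\to\infty$. ∎

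## 5. Classification

### 5.1. Kleinian singularities

If $\Gamma_Y=\mathbb Z_N$, Lemma 4.2 identifies $Y$ with a Gibbons–Hawking space
$$V\,|dx|^2+V^{-1}\vartheta^2,\qquad V=\sum_a\frac{n_a}{2|x-x_a|},\qquad \sum_a n_a=N.$$
There are at least two centres $x_1<x_2<\cdots$, all on the $x^1$-axis of $\mathbb R^3$. We use the following standard facts (see [B2, Appendix]).

* The point over $x_a$ has local group $\mathbb Z_{n_a}$.
* The exceptional curves lie over the intervals $[x_a,x_{a+1}]$, with area form $dx^1\wedge\vartheta$.
* We may take $m=\sum n_a|x-x_a|$.
* At infinity, $m\sim\frac12(|z|^2+|w|^2)$ and $Nx^1\sim\frac12(|z|^2-|w|^2)$. The function $x^2+ix^3$ is holomorphic.

For $N=2$, $Y$ is the smooth space EH.

**Lemma 5.1.** *Suppose $\Gamma_Y\ne\mathbb Z_2$, and let $\kappa_\infty$ be the limit of $\kappa(u_Y)$ at infinity. One of the following holds.*

1. *$\Gamma_Y=\mathbb Z_3$ and there are three simple centres. If their spacings are $l_1,l_2$, then $\kappa_\infty=\frac{|l_1-l_2|}{3(l_1+l_2)}$.*
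2. *$\Gamma_Y=\mathbb Z_N$, there are two centres, and $\kappa_\infty=|n_1-n_2|/N$.*
3. *$\Gamma_Y$ is not cyclic, the only exceptional curve is the one at the trivalent node of the Dynkin diagram, and $\kappa_\infty=0$.*

*In all cases $\kappa_\infty<1$, while $\kappa(u_Y)(q)\ge1$ at every singular point $q$ of $Y$.*

*Proof.* By (a), $u_Y-m$ is harmonic with at most quadratic growth. Such a function is determined by its polynomial part at infinity, which is a $\Gamma_Y$-invariant harmonic polynomial of degree at most two.

*Cyclic case.* For $N\ge3$ these polynomials form a space of dimension four. So $u_Y-m$ is an affine function of $x\in\mathbb R^3$. On the axis, $u_Y$ equals
$$f(t)=\sum_a n_a|t-x_a|+\beta t+\beta_0,\qquad\text{and}\qquad \kappa_\infty=|\beta|/N.$$
The function $f$ is convex and piecewise affine, and its slope increases strictly at each centre. By (b), it vanishes at the midpoint of every interval $[x_a,x_{a+1}]$.

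A convex function with three zeros vanishes between them, which the corners forbid. So there are at most two intervals.

Suppose first that every $n_a=1$. Then $N=3$, and the slopes on the two intervals are $\beta-1$ and $\beta+1$. The midpoint conditions give $(1-\beta)l_1=(1+\beta)l_2$. This is case 1.

Suppose now that some $n_a\ge2$. By (c), $f(x_a)=0$. So $f$ vanishes identically on an adjacent interval, and is strictly positive outside it. There is therefore no other interval. The slope on this interval is $n_1-n_2+\beta=0$. This is case 2.

*Noncyclic case.* The only invariant polynomials in question are constants. So $u_Y-m$ is constant and $\kappa_\infty=0$.

The space $Y$ is obtained from the minimal resolution by contracting some curves. On the minimal resolution, the scaling action fixes the central curve $\Sigma_0$ pointwise, because it fixes its three intersection points with the arms. The holomorphic 2-form has weight 2. So the weights along the successive curves of an arm, at their inner ends, are $2,4,6,\dots$. The flow therefore moves outward along each arm.

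On $Y$ this is the gradient flow of $u_Y$. The function $u_Y$ is constant on the image of $\Sigma_0$. The constant is zero, by (b) if that image is a curve and by (c) if it is a point. Hence $u_Y>0$ almost everywhere on any uncontracted curve of an arm, contradicting (b). So all the arms are contracted, and $\Sigma_0$ is not. This is case 3.

Finally, in cases 2 and 3 each singular point $q$ lies on a holomorphic curve on which $u_Y\equiv0$. In a uniformizing chart $du_Y(q)=0$ by invariance, so $\nabla^2u_Y(q)$ vanishes on a complex line. Since $\Delta u_Y=4$, the $J$-invariant part of this Hessian has eigenvalues $1\pm\kappa$. It is not positive definite, so $\kappa\ge1$. ∎

**Proof of Theorem B.** By (d) and Lemma 5.1, every bubble other than the first has $\kappa_\infty\ge1$. By Lemma 5.1 again, its group is $\mathbb Z_2$ and it is EH. So the first bubble has only $A_1$ points.

In case 2 this forces $n_1,n_2\le2$. We get either $A_2$ with $\kappa_p=1/3$, or $A_3$ with $\kappa_p=0$. In case 3 it forces all three arms to have length one, which is $D_4$. Case 1 gives $A_2$ with $\kappa_p<1/3$ and the stated spacing ratio. The uniqueness in Lemma 4.2 identifies the metrics. ∎

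### 5.2. General groups: the obstruction in Theorem A

Now let $\Gamma\subset SO(4)$ be arbitrary. The bundle $\Lambda^+$ is flat on each $Y^{\rm reg}$. Its holonomy on each end is the natural representation of the corresponding group. These flat bundles therefore glue to a flat bundle on $U_i$. By Lemma 2.2 and van Kampen's theorem, $\Gamma\to\pi_1(U_i)$ is onto.

So the holonomy cover $\tilde U_i$ has deck group $G=\Gamma/\Gamma'$, where $\Gamma'=\Gamma\cap SU(2)$. The covers $\tilde U_i$ form an admissible desingularization of a point with group $\Gamma'$. Their bubbles cover the original nonflat bubbles, so $\Gamma'\ne1$. Hence $\det R(p)=0$.

Assume that the rank is two. Then $\Gamma'$ has type $A_1$, $A_2$, $A_3$ or $D_4$. The eigenline of $\lambda_i$ is trivial on each bubble, hence on $\tilde U_i$. The group $G$ acts on its unit sections by signs.

Suppose that $\phi\in G\setminus\{1\}$ acts with sign $+$. It then acts holomorphically on the first bubble. It preserves the exceptional tree of rational curves, so it has a fixed point. Since $\phi$ acts freely on the regular part, this point is singular. Thus $\phi$ acts holomorphically on the child attached there. That child is smooth, and the same argument gives a contradiction. Therefore $|G|\le2$.

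If $|G|=2$, then $\chi(\tilde U_i)$ is even. The four types have $\chi=2,3,4,5$, so $\Gamma'$ is $\mathbb Z_2$ or $\mathbb Z_4$. A group of order 4 or 8 acting freely on $S^3$ is cyclic or quaternion. A quaternion group lies in one of the two $SU(2)$ factors, so it cannot have $|G|=2$. Hence $\Gamma$ is $\frac14(1,1)$ or $\frac18(1,3)$.

This proves Theorem A except for the examples, which are in Section 7. ∎

## 6. Proof of Theorem C

Let $B=-\operatorname{div}+\frac12d\operatorname{tr}$ be the Bianchi operator.

### 6.1. Existence of the path

We show that the differential of the map $\gamma\mapsto(\lambda(p_a))_a$ is onto, where the $p_a$ are the singular points. The argument, by duality and unique continuation, follows [B1, §12].

Suppose it is not onto. Then a nontrivial combination $\ell(h)$ of the first variations of the corresponding eigenvalues of $W_+(p_a)$ vanishes on all the variations $\dot g$ induced by variations $\dot\gamma$ of the conformal infinity.

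The distribution $\ell$ annihilates Lie derivatives, so it is divergence-free. By nondegeneracy, solve $Pk=\ell-\frac12(\operatorname{tr}\ell)g_0$ with $k$ in $L^2$ near infinity. Then $(\nabla^*\nabla+3)Bk=0$, so $Bk=0$. Thus $\mathcal Ek=\ell$, where $\mathcal E$ is the self-adjoint linearization of $\mathrm{Ric}-\frac12\mathrm{Scal}\,g-3g$.

Near infinity, put $k$ in geodesic gauge. It becomes $\xi^{-2}(\xi^3k_3+\cdots)$, where $\xi$ is a boundary defining function and $k_3$ is trace-free. Green's formula shows that $\ell(\dot g)$ is a fixed nonzero multiple of $\int_{\partial X}\langle k_3,\dot\gamma\rangle$. So $k_3=0$.

By [B4, Théorème 2], an infinitesimal Einstein deformation in geodesic gauge with norm $o(\xi^3)$ vanishes near the boundary. Hence $k=\mathcal L_Vg_0$ near infinity.

This equation for $V$ is of finite type, and $g_0$ and $k$ are real analytic away from the $p_a$. So its solutions continue along all paths there. We obtain $k=\mathcal L_Vg_0$ on a punctured uniformizing ball around each $p_a$. Since $k=O(r^{-4})$, with corresponding bounds on derivatives, we have $V=O(r^{-3})$. The linearized curvature of $k$ is then $\mathcal L_V\mathrm{Rm}=O(r^{-4})$.

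On the other hand, at a point that occurs in $\ell$, the leading term of $k$ is $A_{iljn}\partial_l\partial_nr^{-2}$ for a nonzero self-dual Weyl tensor $A$. Up to a factor, this is the leading term of EH at infinity. Its linearized curvature is nonzero and of order $r^{-6}$. This is a contradiction.

### 6.2. An approximate solution

We describe the construction at one singular point $p$. It is performed at all of them simultaneously, with independent parameters. Put $N=|\Gamma|\in\{2,3\}$, $\sigma=\varepsilon^2$ and $\delta=1/10$. The hypothesis on the path says that
$$\lambda(g_\sigma)(p)=\mu\nu s\sigma+O(\sigma^2)\qquad\text{with }s>0.$$
Choose equivariant coordinates, harmonic for $g_0$, such that $R_0:=R(g_0)(p)$ annihilates $\omega_1$ and
$$g_\sigma=e+H_2+H_3+H',\qquad H'=O(r^4+\sigma r^2).$$
Here $H_d$ is homogeneous of degree $d$, and $B_eH_d=0$, $P_eH_2=-3e$, $P_eH_3=0$.

Let $Y$ be the Gibbons–Hawking space with $N$ simple centres on the $x^1$-axis, centre of mass $0$, and spacings $l\in(0,\infty)^{N-1}$. In its standard ALE coordinates, $m=\rho^2/2+o(1)$ and the $x^j$ are quadratic forms.

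Let $\mathcal H\cong H^2(Y;\mathbb R)$ be the space of $L^2$ harmonic 2-forms. These are anti-self-dual and $O(\rho^{-4})$. The decaying kernel $\mathcal O$ of $P_Y$ consists of the tensors $o(c)=\sum\omega_j\circ c_j$ with $c\in\mathcal H^3$. We normalize $\circ$ so that, for a metric with trace-free Ricci tensor $\sum\omega_j\circ c_j$, equation (1) becomes
$$da_1+a_2\wedge a_3=-R\omega_1+c_1,\quad\text{and cyclically.} \tag{8}$$
We use the following consequence of weighted Fredholm theory on $Y$. For $\beta\in(-2,1)\setminus\{0\}$ and $f=O(\rho^{\beta-2})$, one can solve $P_Yh=f+o(c)$ with $h=O(\rho^\beta)$, and $-o(c)$ is the $L^2$ projection of $f$ on $\mathcal O$.

This gives tensors $h_d=H_d+O(\rho^{d-4+\delta})$, for $d=2,3$, which solve
$$P_Yh_2=-3g_Y,\qquad P_Yh_3=0$$
modulo terms $o(c)$. The 1-forms $Bh_d$ are harmonic and decay, so they vanish.

In both equations $c=0$. Indeed, linearizing (8) gives $d\dot a_j=-\dot R\omega_j+c_j$. So the self-dual forms $\dot R\omega_j$ are closed, and the entries of $\dot R$ are harmonic. For $d=2$ they tend to $R_0$ at infinity. For $d=3$ they tend to $0$, since there is no invariant linear function. Hence $\dot R=R_0$ or $\dot R=0$, respectively. The forms $R_0\omega_j$ are exact, so $c_j$ is exact and vanishes.

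Fix a nonzero compactly supported cutoff $\chi\ge0$, and normalize $h_d\perp\chi\mathcal O$. Then add $o(0,z_2,z_3)$ to $h_2$, where $z=(z_2,z_3)\in\mathcal H^2$. The parameters $(l,z)$ will range over a compact set.

Let $\psi$ be a cutoff supported in the end of $Y$ and equal to 1 near infinity. Put
$$\hat g=g_Y+\varepsilon^2h_2+\varepsilon^3h_3+\psi\,H'(\varepsilon y).$$
For large $\rho$, the components of $\hat g$ are $g_\sigma(\varepsilon y)+T$, where
$$T=(g_Y-e)+\varepsilon^2(h_2-H_2)+\varepsilon^3(h_3-H_3).$$
Cut off $T$ at a fixed small value of $r=\varepsilon\rho$. Then $\varepsilon^2\hat g$ extends by $g_\sigma$ to a metric $g^\varepsilon$ on the minimal resolution.

Let $E=\mathrm{Ric}(\hat g)+3\varepsilon^2\hat g$. On compact subsets of $Y$ we have $E=\varepsilon^4E_4+O(\varepsilon^5)$. Moreover
$$|E|_{\hat g}\le C\varepsilon^4\rho^{-2+\delta}, \tag{9}$$
with corresponding bounds on derivatives. To see this, put $t=\varepsilon\rho$. The tensor $T$ is a polynomial in $t$ with coefficients $O(\rho^{-4+\delta})$, and $E$ vanishes when $T=0$. So $\rho^2E$ and its $t$-derivatives are $O(\rho^{-4+\delta})$. Since $E$ vanishes to fourth order at $t=0$, Taylor's formula gives (9). The error from cutting off $T$ satisfies the same bound.

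### 6.3. Solving modulo the obstruction

Extend $\rho$ by a function comparable to $1/\varepsilon$ away from the singular points. Use Hölder norms for $g^\varepsilon$ at the local length scale $\varepsilon\rho$. Give unknowns in $C^{2,\alpha}$ the weight $\rho^\delta\xi^{-1}$, and sources in $C^{\alpha}$ the weight $(\varepsilon\rho)^2\rho^\delta\xi^{-1}$. For $g=g^\varepsilon+h$ we solve
$$\mathrm{Ric}(g)+3g+\tfrac12\mathcal L_{B_{g^\varepsilon}h}\,g=\chi\,o(c),\qquad h\perp\chi\mathcal O. \tag{10}$$
The linearization is $(h,c)\mapsto(\frac12\Delta_L+3)h-\chi o(c)$, where $\Delta_L$ is the Lichnerowicz Laplacian. It is Fredholm of index zero [B0, L].

Its inverse exists and is uniformly bounded. Otherwise there are pairs $(h,c)$ of norm one whose images tend to zero as $\varepsilon\to0$. Consider their rescaled limits.

* On $Y$, a limit satisfies $P_Yh=\chi o(c)$ with $h=O(\rho^{-\delta})$. Pairing with $o(c)$ gives $c=0$. Then $h\in\mathcal O$, and the orthogonality condition gives $h=0$.
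* At intermediate scales, a limit is harmonic on $\mathbb R^4\setminus0$ and $O(r^{-\delta})$. So it vanishes.
* On $X$, a limit has removable singularities and is $O(\xi)$ at infinity. It lies in the $L^2$ kernel of $P$, so it vanishes.

The Fredholm estimate near $\partial X$ is uniform in $\varepsilon$. Together with Schauder estimates, this contradicts the normalization.

The nonlinear terms of (10) satisfy a uniform quadratic estimate, and by (9) the error has norm $O(\varepsilon^{4-2\delta})$. The contraction principle gives a solution, continuous in $(l,z)$, with
$$\|h\|+|c|\le C\varepsilon^{4-2\delta}.$$

If $c=0$, then $g$ is Einstein. Indeed $|\mathrm{Ric}(g)+3g|_g=O(\varepsilon^{2-2\delta})$, so $\mathrm{Ric}(g)<0$. The Bianchi identity gives $(\nabla^*\nabla-\mathrm{Ric})B_{g^\varepsilon}h=0$, and the maximum principle gives $B_{g^\varepsilon}h=0$.

To find $c$, pair (10) on $Y$ with an element $o'\in\mathcal O$ cut off at $\rho\sim\varepsilon^{-1/2}$. There are three error terms:

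* $P_Yh$ contributes $O(\varepsilon^{5-2\delta})$, after integration by parts;
* the difference between the linearized operator and $P_Y$ contributes $O(\varepsilon^{6-2\delta})$;
* the nonlinear terms contribute $O(\varepsilon^{8-4\delta})$.

By (9) and dominated convergence,
$$\varepsilon^{-4}\langle\chi o(c),o'\rangle_{L^2}\longrightarrow\langle E_4,o'\rangle_{L^2} \tag{11}$$
uniformly in $(l,z)$. Let $o(\bar c)$ be the projection of $E_4$ on $\mathcal O$. It remains to find an isolated zero of $\bar c(l,z)$ with nonzero Brouwer degree.

### 6.4. Computing the obstruction

Solve $P_Yh_4=-E_4+o(\bar c)$ with $h_4=O(\rho^\delta)$. The Bianchi identity gives $BE_4=0$, so $Bh_4=0$ as before. On compact sets, $\tilde g=\hat g+\varepsilon^4h_4$ therefore satisfies
$$\mathrm{Ric}(\tilde g)+3\varepsilon^2\tilde g=\varepsilon^4o(\bar c)+O(\varepsilon^5).$$
Transport the frame $\omega_j$ by the positive square root of $g_Y^{-1}\tilde g$. In the resulting frame $\omega_j+\varepsilon^2\dot\omega_j+\cdots$, write
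$$a_j=\varepsilon^2b_j+O(\varepsilon^3),\qquad R(\tilde g)=\varepsilon^2R_0+\varepsilon^4S+O(\varepsilon^5).$$
Since $db_j=-R_0\omega_j$, each $b_j$ is exact on each exceptional sphere $\Sigma$. Integrating the $\varepsilon^4$ coefficient of (8) over $\Sigma$ gives
$$\int_\Sigma\bar c_j=\int_\Sigma S_{j1}\,\omega_1+\sum_k(R_0)_{jk}\int_\Sigma\dot\omega_k. \tag{12}$$

We now determine $S$. Because the $\bar c_j$ are closed, the Bianchi identity for (8) shows that $R(\tilde g)$ is divergence-free modulo $O(\varepsilon^5)$. Its trace is constant to the same order. So (2) holds modulo $O(\varepsilon^5)$.

The $\varepsilon^4$ coefficient of (2) expresses $\Delta_YS$ in terms of $R_0$ and $b$. The terms containing $b$ are commutators with $R_0$, whose $(1,1)$ entries vanish. Hence $\Delta_YS_{11}=-4\mu\nu$.

At infinity, $T+\varepsilon^4h_4$ contributes only $O(\rho^{-2+\delta})$ to $S$. So up to $o(1)$, $S$ is the quadratic Taylor term of $R(g_0)$ at $p$ plus the constant $\partial_\sigma R(g_\sigma)(p)|_{\sigma=0}$. By the maximum principle, these data determine $S$.

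Changing $z$ adds a fixed nonzero multiple of the closed form $z_k$ to $\dot\omega_k$. This leaves $b$ unchanged, and hence $S$. By (12), $\bar c_1$ depends only on $l$. Since $R_0$ has rank two, $(\bar c_2,\bar c_3)$ is an invertible affine function of $z$ for each $l$.

It remains to solve $\bar c_1(l)=0$. By (12), this says that $u=-S_{11}/\mu\nu$ has mean zero on each $\Sigma$.

*Case $N=2$.* Here $u=m+q-s$, where $q$ is the harmonic extension of a harmonic quadratic form. Its average under the $SU(2)$ action is zero, so it has mean zero on $\Sigma$. Since $m=l$ on $\Sigma$, the equation is $l-s=0$.

*Case $N=3$.* On the axis, $u=m+\beta x^1-s$ with $|\beta|=3\kappa_p<1$. The values of $u$ at the two midpoints are affine functions of $l$. They are equal exactly when
$$l_1-l_2=\beta(l_1+l_2).$$
This line meets the positive quadrant in a ray. Along the ray, the common value of $m+\beta x^1$ is linear in $l$, and it is positive because $m\ge3|x|$ and $m>0$. Since $s>0$, there is a unique solution $l$. It is positive and nondegenerate.

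Thus $\bar c$ has an isolated zero of degree $\pm1$. With several singular points, $\bar c$ is the product of these maps. By (11), $c$ has a zero for every small $\varepsilon$. The corresponding Einstein metric has conformal infinity $\gamma_\sigma$ and converges to $g_0$. ∎

## 7. All six singularities occur

Let $\sigma_1,\sigma_2,\sigma_3$ be the standard left-invariant forms on $S^3\subset\mathbb H$, with $\sigma_2^2+\sigma_3^2$ the metric of the unit 2-sphere. For $0<n\le1/\sqrt6$, consider the Taub–Bolt and Taub–NUT metrics with $\mathrm{Ric}=-3g$ (see [CEJM]):
$$g_n=\frac{t^2-n^2}{Q}\,dt^2+\frac{4n^2Q}{t^2-n^2}\,\sigma_1^2+(t^2-n^2)(\sigma_2^2+\sigma_3^2),$$
$$Q=(t+n)^3(t-3n)+(t+n)^2-\frac{t}{27n^3},\qquad t\ge t_0=\frac1{3n}-n .$$
One has $Q(t_0)=0$, $Q'(t_0)=(t_0^2-n^2)/n$, and $Q>0$ for $t>t_0$.

For $n<1/\sqrt6$, $g_n$ is a smooth Poincaré–Einstein metric on $T^*S^2$. For $n=1/\sqrt6$, the formula gives a smooth Poincaré–Einstein metric $g_*$ on $\mathbb R^4$. As $n\uparrow1/\sqrt6$, the metrics $g_n$ converge to $g_*/\{\pm1\}$.

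For the orientation in which the zero section has self-intersection $-2$, the eigenvalues of $R$ are
$$-1+w,\quad -1-\tfrac w2,\quad -1-\tfrac w2,\qquad w=\big(3n(t+n)\big)^{-3}\in(0,1].$$
So $R$ is uniformly bounded. It has rank two at $t=t_0$ and is negative definite elsewhere.

These metrics and their finite quotients are nondegenerate. On pure-trace tensors, $2P=\nabla^*\nabla+6$. Trace-free tensors are $\Lambda^+$-valued anti-self-dual 2-forms, and for them the Weitzenböck formula gives
$$2P=d_\nabla d_\nabla^*+d_\nabla^*d_\nabla-2R$$
(compare [FKS]). Neither operator has an $L^2$ kernel.

Left multiplication by unit quaternions and right multiplication by $j$ are isometries. Left multiplication preserves $W_+(g_*)(0)\ne0$, so it is our $SU(2)$. Right multiplication by $j$ acts antipodally on the zero section. The six examples are as follows.

* **$A_1$.** Take $g_n$ with $n\uparrow1/\sqrt6$.
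* **$\frac14(1,1)$.** Take the quotients of $g_n$ by the free involution $y\mapsto yj$ of $T^*S^2$.
* **$A_2$.** The orbifold $g_*/\mathbb Z_3$ has $\kappa_p=0$, because $\lambda$ is radial. Apply Theorem C.
* **$A_3$, $D_4$ and $\frac18(1,3)$.** Let $\Gamma$ be, respectively, $\mathbb Z_4\subset SU(2)$, the quaternion group in $SU(2)$, or the group generated by $y\mapsto e^{i\pi/4}yj$. The quotient of $g_n$ by $\Gamma/\{\pm1\}$ has two, three or one singular points. All are of type $A_1$ and lie on the zero section, where $R$ has rank two. By Theorem C, each quotient is a limit of smooth Poincaré–Einstein manifolds. By Lemma 2.1, $|W_+|^2$ does not concentrate in these limits. Since $W_+(g_n)$ is uniformly bounded, a diagonal sequence converges to $g_*/\Gamma$ and satisfies (5).

This completes the proof of Theorem A. ∎

Finally, let $\Gamma$ have type $A_k$ ($k\ge4$), $D_k$ ($k\ge5$) or $E_k$. The orbifold $g_*/\Gamma$ is nondegenerate and has rank $R(p)=2$, so it is partially desingularized by [B2]. The condition rank $R(p)\ge2$ is open. By Theorem A, neither $g_*/\Gamma$ nor any nearby Einstein orbifold can be desingularized by smooth Einstein metrics on the minimal resolution.

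## References

[A1] M. Anderson, *Ricci curvature bounds and Einstein metrics on compact manifolds*, J. Amer. Math. Soc. 2 (1989).

[A2] M. Anderson, *Einstein metrics with prescribed conformal infinity on 4-manifolds*, Geom. Funct. Anal. 18 (2008).

[Ba] S. Bando, *Bubbling out of Einstein manifolds*, Tohoku Math. J. 42 (1990), with correction and addition.

[BKN] S. Bando, A. Kasue, H. Nakajima, *On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth*, Invent. Math. 97 (1989).

[B0] O. Biquard, *Métriques d'Einstein asymptotiquement symétriques*, Astérisque 265 (2000).

[B1] O. Biquard, *Désingularisation de métriques d'Einstein. I*, Invent. Math. 192 (2013); arXiv:1105.4904.

[B2] O. Biquard, *Désingularisation de métriques d'Einstein. II*, Invent. Math. 204 (2016); arXiv:1311.0956.

[B3] O. Biquard, *Non dégénérescence et singularités des métriques d'Einstein asymptotiquement hyperboliques en dimension 4*, Math. Ann. 372 (2018); arXiv:1704.05389.

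[B4] O. Biquard, *Continuation unique à partir de l'infini conforme pour les métriques d'Einstein*, Math. Res. Lett. 15 (2008); arXiv:0708.4346.

[CEJM] A. Chamblin, R. Emparan, C. Johnson, R. Myers, *Large N phases, gravitational instantons and the nuts and bolts of AdS holography*, Phys. Rev. D 59 (1999).

[CN] J. Cheeger, A. Naber, *Regularity of Einstein manifolds and the codimension 4 conjecture*, Ann. of Math. 182 (2015).

[D] A. Derdziński, *Self-dual Kähler manifolds and Einstein manifolds of dimension four*, Compositio Math. 49 (1983).

[FKS] J. Fine, K. Krasnov, M. Singer, *Local rigidity of Einstein 4-manifolds satisfying a chiral curvature condition*, Math. Ann. 379 (2021).

[K] P. Kronheimer, *The construction of ALE spaces as hyper-Kähler quotients* and *A Torelli-type theorem for gravitational instantons*, J. Differential Geom. 29 (1989).

[L] J. Lee, *Fredholm operators and Einstein metrics on conformally compact manifolds*, Mem. Amer. Math. Soc. 183 (2006).

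[LO] C. LeBrun, T. Ozuch, *Desingularizations of conformally Kähler, Einstein orbifolds*, arXiv:2601.19215.

[O1], [O2] T. Ozuch, *Noncollapsed degeneration of Einstein 4-manifolds, I* and *II*, Geom. Topol. 26 (2022).

[O3] T. Ozuch, *Higher order obstructions to the desingularization of Einstein metrics*, Camb. J. Math. 9 (2021); arXiv:2012.13316.
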